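\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Qab}{\mathbb Q^{\rm ab}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\Gad}{\mathbf G_{\rm ad}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Powers of finite groups as geometric Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D\`ebes and Harbater proved that each finite simple group $G$ has a power $G^n$ that is a geometric Galois group over a given field $k$. We remove the simplicity assumption and control the exponent. For any finite group, every sufficiently large $n$ works, over all fields at once. For a simple group, $n=1$ works as soon as $k$ contains the roots of unity: every finite simple group is a regular Galois group over $\Qab$. The simple Suzuki and large Ree groups over $\Ff_q$ are regular already over the real cyclotomic field $\Qq(\zeta_{q-1})^+$. Infinitely many of them, and infinitely many of the groups $E_7(2^f)$ and $E_8(2^f)$, are geometric Galois groups over $\Qq$ itself.
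\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. Following \cite{DH}, call a finite group $G$ a \emph{geometric Galois group} over $k$ if some $k$-regular extension of $k(T)$ becomes Galois with group $G$ over $\overline k(T)$. If that extension can be taken Galois over $k(T)$, then $G$ is a \emph{regular Galois group} over $k$. Both properties pass to overfields of $k$. This paper is about the following question.

\smallskip
\centerline{Given $G$ and $k$, for which $n\ge1$ is $G^n$ a geometric Galois group over $k$?}
\smallskip

D\`ebes and Harbater showed that some $n$ exists if $G$ is simple, and that $n=1$ works over $\Qab$ if $G$ has a weakly rigid tuple of classes \cite[Corollaries 3.15, 3.17]{DH}. We strengthen these results in three ways. Over a Hilbertian field, each conclusion below also gives a pre-Galois group, by \cite[Propositions 3.1, 3.5]{DH}.

\subsection{Arbitrary groups}

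\begin{theorem}\label{thm:all}
For every finite group $G$ there is an integer $n_0$ such that $G^n$ is a geometric Galois group over every field, for every $n\ge n_0$. In characteristic $0$ every $n\ge r^2|G|^r$ works, where $r=\sum_i\max(2,\varphi(e_i))$ and the $e_i$ are the orders of a set of generators of $G$.
\end{theorem}

A non-abelian simple group is generated by at most four involutions \cite{MSW}, so in that case the bound is at most $64|G|^8$. The proof rests on Harbater's patching \cite{Ha2}. Points of large degree on covers are used for a related purpose in \cite[Appendix A]{KN}.

\subsection{Simple groups}

\begin{theorem}\label{thm:simple}
Every finite simple group is a regular Galois group over $\Qab$.
\end{theorem}

In positive characteristic the analogous statement is known \cite{Ha1}. So for simple groups $n=1$ works over every field containing all roots of unity, with no rigidity hypothesis.

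By work of Belyi \cite{Be}, Malle \cite{Ma1}, L\"ubeck--Malle \cite{LM} and others, Theorem~\ref{thm:simple} holds for the alternating, sporadic and classical groups, the Tits group, and the exceptional groups of odd characteristic; see \cite[Chapter II]{MM}. We use those results and the classification. What remains is the exceptional groups in characteristic $2$. Only some of these are covered in \cite{MM}, and we treat them all.

\subsection{The exponent over $\Qq$}

\begin{theorem}\label{thm:Q}
\leavevmode
\begin{enumerate}
\item Let $m>1$ be an odd integer such that the order $f$ of $2$ modulo $m$ is odd, and let $G$ be ${}^2B_2(2^f)$ or ${}^2F_4(2^f)$. Then $G$ is a regular Galois group over $\Qq(\zeta_m)^+$, and $G^n$ is a geometric Galois group over $\Qq$ for $n=\varphi(m)/2f$.
\item Infinitely many of the groups $E_7(2^f)$, and infinitely many of the groups $E_8(2^f)$, are geometric Galois groups over $\Qq$.
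\end{enumerate}
\end{theorem}

In (a) the choice $m=2^f-1$ covers every odd $f\ge3$. The choice $m=7^{j+1}$ gives $f=3\cdot7^j$ and $n=1$, for every $j\ge0$.

We do not obtain $n=1$ for all simple groups over $\Qq$. Nor do we obtain it for all finite groups over $\Qab$, which would be equivalent to the regular inverse Galois problem over that field \cite[Remark 3.14]{DH}.

Section~\ref{sec:powers} proves Theorem~\ref{thm:all}. Section~\ref{sec:ree} treats the Suzuki and Ree groups, and Section~\ref{sec:exc} the other exceptional groups.

\section{Powers of finite groups}\label{sec:powers}

We first trade a constant field extension for a power of the group. We then produce constant extensions of every large degree.

\subsection{Restriction of scalars}

\begin{lemma}\label{lem:res}
Let $k$ be perfect and $[k':k]=n$. Let $N/\overline k(T)$ be Galois with group $G$, with at most $r$ branch points, and stable under $\Gal(k')$. If $k$ is finite, assume $|k|^{n/2}>nr^2$. Then $G^n$ is a geometric Galois group over $k$.
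\end{lemma}

\begin{proof}
After a change of variable over $k'$, the branch locus $D$ avoids $\infty$. Let $\tau_1,\dots,\tau_n\in\Gal(k)$ represent the embeddings of $k'$. For $i\ne j$, the $k$-linear map $c\mapsto\tau_i(c)-\tau_j(c)$ on $k'$ has a proper subfield as its kernel. Hence there is $c\in k'$ for which the sets $\tau_i(D+c)$ are pairwise disjoint. Indeed $c$ must avoid finitely many proper affine subspaces if $k$ is infinite, and at most $nr^2|k|^{n/2}$ elements if $k$ is finite.

Translate $N$ by $c$. Its $n$ conjugates have disjoint branch loci, so they are linearly disjoint. Their compositum has group $G^n$ and is stable under $\Gal(k)$. It descends to $k$ as a field extension by \cite[Theorem 3.11(a)]{DH}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

It suffices to treat prime fields. For the $i$-th generator, choose a regular cyclic cover of $\Pp^1_\Qq$ of degree $e_i$ that is totally split at $\infty$ and whose branch locus $D_i$ has at most $\max(2,\varphi(e_i))$ points. Patching these covers \cite[\S2]{Ha2} gives a regular $G$-cover over $\Qq((s))$ branched at $\bigcup_i(i+sD_i)$.

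As $s$ varies, the $G$-covers with this branch locus form a cover of the $s$-line of degree at most $|G|^r$, with at most $\binom r2+1$ branch points. The component through our $\Qq((s))$-point is geometrically irreducible. Its smooth completion has a rational point, and its genus $\gamma$ satisfies $2\gamma\le r^2|G|^r$. For $n\ge r^2|G|^r$, Riemann--Roch gives a function of degree $n$ on this curve. Hilbert's irreducibility theorem then gives infinitely many points of degree $n$. Lemma~\ref{lem:res} settles the case $k=\Qq$.

For finite fields we use a standard argument (cf.\ \cite{FV,Po}). For each prime field $k$, the group $G$ is regular over $k((s))$ \cite{Ha2}. So there is a family of geometrically connected $G$-covers over a geometrically irreducible $k$-variety. The family for $\Qq$ extends to almost all characteristics. Apply the Lang--Weil estimate to it and to the finitely many remaining families. This gives $n_1$ and $r_1$ such that $G$ is regular over $\Ff_{p^n}$, with at most $r_1$ branch points, for all $p$ and all $n\ge n_1$. Lemma~\ref{lem:res} applies once also $2^{n/2}>nr_1^2$. \qed

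\section{Suzuki and Ree groups}\label{sec:ree}

Write the group as $G=\bG^F$, with $\bG=\Sp_4$ or $F_4$ over $\overline\Ff_2$. We construct a local system with group $\bG$ on $\Pp^1\smallsetminus\{\pm1,\pm s\}$, on which $x\mapsto-x$ acts as $F$. As $s$ varies, its fiber at the fixed point $x=0$ gives the required $G$-cover.

Keep $m,f$ as in Theorem~\ref{thm:Q}(a). Put $q=2^f$ and $\theta=2^{(f+1)/2}$, and fix $t\in\Ff_q^\times$ of order $m$. Since $\theta^2\equiv2\pmod m$, a congruence $a+b\theta\equiv0\pmod m$ forces $m\mid a^2-2b^2$. The prime factors of $m$ are at least $7$ and differ from $17$. All non-vanishing assertions modulo $m$ below follow from these two facts.

\subsection{A symmetric quadruple}

Let $\bT$ be a split maximal torus and $\phi$ the Frobenius over $\Ff_2$. The roots of $\Sp_4$ are $\pm2e_i$ and $\pm e_1\pm e_2$. Those of $F_4$ are $\pm e_i\pm e_j$, $\pm e_i$, and the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$, which we denote by their signs. A vector $x$ also denotes the element of $\bT$ on which each weight $\gamma$ takes the value $t^{(\gamma,x)}$. We use the following data.
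\[
\begin{array}{c|c|c}
&\Sp_4&F_4\\ \hline
\sigma(x)&(x_1-x_2,\,-x_1-x_2)&(x_4-x_3,\,-x_3-x_4,\,-x_1-x_2,\,x_1-x_2)\\
\Psi&\pm2e_1&\pm\{e_1+e_2,\ e_1+e_3,\ e_2-e_3\}\\
\Psi'&\pm(e_1-e_2)&\pm\{e_3,\ ({+}{+}{+}{-}),\ ({+}{+}{-}{-})\}\\
g_1&(0,\theta)&(-\theta,\theta,\theta,-2)\\
g_2&(1,1)&(1+\theta,1-\theta,0,2)\\
g=g_1g_2&(1,1+\theta)&(1,1,\theta,0)\\
h=g_1^{-1}g_2&(1,1-\theta)&(1+2\theta,1-2\theta,-\theta,4)
\end{array}
\]
The similarity $\sigma$ satisfies $\sigma^2=2$. After rescaling, it induces an involution $\gamma\mapsto\gamma'$ of the roots that exchanges the two lengths and sends $\Psi$ to $\Psi'$. Let $F$ be the isogeny with $F(x_\gamma(u))=x_{\gamma'}(u^\theta)$ for $\gamma$ short and $F(x_\gamma(u))=x_{\gamma'}(u^{\theta/2})$ for $\gamma$ long. Then $F^2=\phi^f$, the maps $F$ and $\phi$ commute, and $\bG^F\cong G$. On the $m$-torsion of $\bT$, the map $F$ acts as $\sigma/\theta$. Hence
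\[F(g)=g^{-1},\qquad F(h)=h.\]

Let $S,S'$ be the subgroups with root systems $\Psi,\Psi'$, and let $\bT_1,\bT_2$ be their centralizers in $\bT$. On points $\bT=\bT_1\times\bT_2$, and $g_i\in\bT_i$.

We define a module $U$ for $\langle S,g\rangle$ and a polynomial $\pi$. For $\Sp_4$, let $v_{\pm1},v_{\pm2}$ be the weight basis of the natural module, and put
\[U=\langle v_1,v_{-1}\rangle,\qquad \lambda=t^{1+\theta},\qquad \pi=(X-\lambda)(X-\lambda^{-1}).\]
For $F_4$, both $S$ and $g$ lie in the subgroup $\SL_4$ with roots $\pm e_i\pm e_j$ ($i,j\le3$). Its natural module is the sum of a $3$-dimensional $S$-module $U$ and a line. With $\lambda=t^{-\theta/2}$, the element $g$ has eigenvalues $t^{\theta/2\pm1},\lambda$ on $U$ and $\lambda$ on the line. Put $\pi=(X-1)^2(X-\lambda^{-1})$.

\begin{lemma}\label{lem:factor}
There is a transvection $A\in S(\Ff_q)$ such that $B=Ag$ has characteristic polynomial $\pi$ on $U$. It is unique up to $\bT$-conjugacy, and all entries of $A-1$ on $U$ are nonzero. Moreover $\dim A^{\bG}+\dim B^{\bG}=\dim\bG$.
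\end{lemma}

\begin{proof}
The eigenvalues $\mu_i$ of $g$ on $U$ are distinct and are not roots of $\pi$. For $A=1+(a_ib_j)$ we have
\[\frac{\det(X-Ag)}{\det(X-g)}=1-\sum_i\frac{a_ib_i\mu_i}{X-\mu_i}.\]
So the condition on $B$ prescribes the products $a_ib_i$, and they lie in $\Ff_q^\times$. Comparing constant terms gives $\det A=1$. This proves the first two sentences.

For $\Sp_4$, the element $B$ is semisimple with eigenvalues $\lambda^{\pm1}$, and the dimensions are $4+6$. For $F_4$, the element $B$ has a Jordan block of size $2$ on $U$, since otherwise $B$ and $g$ would share an eigenvalue. Thus $B$ is conjugate to $\gamma^\vee(\lambda)x_\delta(1)$ with $\gamma,\delta$ orthogonal long roots, and the dimensions are $16+36$.
\end{proof}

Put $A'=F(A)$ and $B'=F(B)$. Since $AB=g$, the quadruple
\[\rho_t=(A,B,A',B')\]
has product $1$. The decomposition $\bT=\bT_1\times\bT_2$ shows that
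\begin{equation}\label{eq:glue}
\text{conjugating $(A,B)$ and $(A',B')$ independently by $\bT$ preserves the class of $\rho_t$.}
\end{equation}
Together with Lemma~\ref{lem:factor}, this gives $\phi(\rho_t)\sim\rho_{t^2}$, where $\sim$ is conjugacy under $\bG$. Using $-1$ in the Weyl group, it also gives $\rho_{t^{-1}}\sim\rho_t$.

\subsection{Generation}

A long and a short root element either commute, or are conjugate to the two simple root elements of a subgroup $B_2$. So their product has order dividing $4$. In particular $\zeta=(AA')^2$ has order at most $2$, commutes with $A$ and $A'$, and lies in $G$.

\begin{proposition}\label{prop:gen}
The elements $h$ and $\zeta$ generate $G$.
\end{proposition}

\begin{proof}
The element $h$ has order $m$. So it lies in no proper subfield subgroup, and in none of the torus normalizers whose order is prime to $m$.

\emph{Suzuki groups.} By \cite{Su}, a maximal subgroup containing $h$ is monomial, or triangular for some ordering of the weight basis. We may take $A=1+cJ$ on $U$, where $J$ is the matrix with all entries $1$. Then $(1+c)(t+t^{-1})=\lambda+\lambda^{-1}$, so $c\ne0,1$. On $\langle v_1,v_2\rangle$ and $\langle v_{-1},v_{-2}\rangle$, the element $A'$ acts as $1+c'J$ with $c'=c^{\theta/2}$. We find
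\[\zeta v_{\pm2}=v_{\pm2}+cc'(1+c')(v_1+v_{-1})+cc'^2(v_2+v_{-2}).\]
So $\zeta$ is neither monomial nor triangular.

\emph{Ree groups.} Let $V$ be the $26$-dimensional module whose nonzero weights are the short roots, and $V_0$ its zero weight space. We claim that $h$ and $\zeta$ have no common eigenvector in $V$. Consider the sets
\[
\begin{array}{ll}
P_1=\{({+}{+}{-}{-}),({-}{-}{-}{-}),({+}{-}{+}{-})\},&Q_1=\{({+}{-}{-}{-}),({+}{-}{+}{-}),-e_2\},\\
P_2=\{-e_3,-e_2,e_1\},&Q_2=\{({+}{-}{-}{+}),e_1,({+}{-}{+}{+})\},\\
P_3=\{({-}{-}{-}{+}),({+}{-}{+}{+}),({+}{+}{-}{+})\},&Q_3=\{e_4,({+}{+}{-}{+}),({+}{+}{+}{+})\}.
\end{array}
\]
In the cycle $P_1,Q_1,\dots,Q_3,-P_1,\dots,-Q_3$, consecutive sets share one weight. Each $\pm P_i$ spans a $3$-dimensional $S$-module, and $S$ is trivial on the other weight spaces. Each $\pm Q_i$ spans a $3$-dimensional $S'$-module. The first weights of the $\pm P_i$ span, with $V_0$, the adjoint module of $S'$. On their respective $3$-dimensional modules, $N=A-1$ and $N'=A'-1$ have rank one and no zero entry.

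The values on $h$ of the roots $({\pm}{\pm}{\pm}{\pm})$ have exponents $\pm\frac12(6\pm\theta)$, $\pm\frac12(2\pm\theta)$, $\pm\frac12(3\theta\pm4)$ and $\pm\frac12(5\theta\pm4)$. So none of these roots is trivial on $h$. The same holds for $\pm e_4$ and for the roots in $\Psi$.

Let $w$ be an eigenvector of $h$, with eigenvalue $\mu$, that is fixed by $\zeta$. Then $NN'w=N'Nw$. The left side vanishes at the first weight of each $\pm Q_i$, so $N'$ kills the $\pm Q_i$-component of $Nw$. The coordinates of $Nw$ at the two shared weights of $\pm Q_i$ are therefore both zero or both nonzero. Going around the cycle, either $w$ has a nonzero component in all six sets $\pm P_i$, or $Nw=0$.

In the first case, use $P_2$ and $-P_2$: two of $\theta,2\theta-1,2\theta+1$, possibly equal, have sum $0$ modulo $m$. This forces $m=7$ and $\mu=1$. But no weight of $P_1$ is trivial on $h$.

In the second case $w$ has no component in any $\pm P_i$, because the three weights of that set take distinct values on $h$. Also $NN'w=0$. If $\mu\ne1$, then $w$ is supported on the first weights of the $\pm Q_i$. The same argument around the cycle shows that all six occur, so $\mu=\mu^{-1}$, which is absurd. If $\mu=1$, then $w\in V_0$, and $NN'w=0$ forces $N'w\in V_0$. Thus $A'$ conjugates a nonzero traceless diagonal $3\times3$ matrix to a diagonal one. Such a matrix has a simple eigenvalue, so $A'$ sends a coordinate line to a coordinate line. This is false, and the claim follows.

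In particular $\zeta\ne1$. So $\zeta$ is conjugate to $x_{e_1}(1)x_{e_1+e_2}(1)$, and $\zeta-1$ has rank $10$ on $V$. By \cite{Ma2}, the maximal subgroups left to exclude are
\[{\rm SU}_3(q).2,\quad {\rm PGU}_3(q).2,\quad {}^2B_2(q)\wr2,\quad \Sp_4(q).2,\]
and the two parabolics. The first two lie in $(A_2\tilde A_2).2$, where $V=9\oplus9\oplus8$, and their involutions have rank $4+4+4$ or $9+3$. The next two lie in $B_4$, which fixes a vector of $V$. The parabolic with Levi type $B_2$ fixes a line. In the other parabolic, an involution outside the unipotent radical has rank at least $12$. So $\zeta$ would lie in the radical, whose fixed space is $h$-stable. Each case contradicts the rank of $\zeta-1$ or the claim.
\end{proof}

Conjugation by $h$ acts on $(A,B)$ as $g$ does, and on $(A',B')$ as $g^{-1}$ does. So $h$ normalizes $H=\langle A,B,A',B'\rangle$. Since $\zeta\in H$ and $G$ is simple, we get $H\supset G$. In particular $H$ has trivial centralizer in $\bG$.

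\subsection{The braid orbit}

\begin{proposition}\label{prop:braid}
On the pure braid orbit of the class of $\rho_t$, the Dehn twists around the pairs $\{A,A'\}$ and $\{A,B\}$ have order at most $2$.
\end{proposition}

\begin{proof}
Let $(a,b,a',b')$ lie in the orbit. The square of the first twist conjugates $a,a'$ by $(aa')^2$, which commutes with both.

For the second twist, note that $H$ fixes no nonzero linear form on ${\rm Lie}(\bG)$. For $F_4$, this holds because $G$ is irreducible on both composition factors. For $\Sp_4$, such a form kills the root spaces, since $g$ is regular. Invariance under $A$ and $A'$ then shows that it kills the coroots of $\Psi$ and $\Psi'$, since $c,c'\ne0,1$. These coroots span ${\rm Lie}(\bT)$.

The product map on the four classes is therefore smooth at every quadruple in the orbit. By Lemma~\ref{lem:factor} its fiber has dimension $\dim\bG$ there. So the $\bG$-orbit of such a quadruple is open in the fiber. The quadruples $(a^u,b^u,a',b')$ with $u\in C_{\bG}(ab)^\circ$ form an irreducible family, which meets at most one open orbit. It thus suffices to show that $x=ab$ satisfies $x^2\in C_{\bG}(x)^\circ$.

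In $\Sp_4$ all component groups of centralizers have order at most $2$. In $F_4$, the element $a-1$ has rank $6$ on $V$ and $\dim V^b=10$, so $\dim V^x\ge4$. Let $x_s$ be the semisimple part of $x$. We use the component groups listed in \cite{LS3}.

If $C(x_s)$ is a proper Levi subgroup, the component group of $C(x)$ is an elementary abelian $2$-group. If $C(x_s)=A_2\tilde A_2$, it is trivial unless $x$ is regular. If $x_s=1$, the image of $x$ is central in the component group, which is $1$, $C_2$, $S_3$ or $D_8$ unless $x$ is regular. In both regular cases $\dim V^x=2$ (see \cite{La} for the second), so they do not occur.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Q}(a)}

Consider the family $\Pp^1\smallsetminus\{\pm1,\pm s\}$ over $Y=\Pp^1_\Qq\smallsetminus\{0,\pm1,\infty\}$, with base point $x=0$ and involution $\iota(x)=-x$. Take $s=1+\varepsilon$. Let $a$ be the straight loop around $1$, and let $b$ be a loop around $s$ such that $ab$ encircles $[1,s]$. With $a'=\iota(a)$ and $b'=\iota(b)$, the profinite fundamental group $\Pi$ of the fiber is generated by $a,b,a',b'$ subject to $aba'b'=1$.

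Let $\Omega$ be the finite set of $\rho:\Pi\to\bG(\Ff_q)$ that satisfy $\rho\iota=F\rho$ and have trivial centralizer in $\bG$. It contains $\rho_t$. The section $x=0$ gives an action of $\pi_1(Y)$ on $\Pi$ that commutes with $\iota$. So we may view $\Omega$ as an \'etale cover of $Y$, with an action of $G\rtimes\langle\phi\rangle$. The group $G$ acts freely, and two points of $\Omega$ that are conjugate under $\bG$ are conjugate under $G$. Let $C$ be the geometric component of $\Omega/G$ through $\rho_t$.

\emph{The $G$-torsor over $C$ is geometrically connected.} Moving $s$ around $1$ conjugates $(A,B)$ by $g^{\pm1}$ and $(A',B')$ by $g^{\mp1}$. So it conjugates $\rho_t$ by $h^{\pm1}$. Moving $s$ twice around the circle $|s|=1+\varepsilon$ fixes $A,A'$ and conjugates $B,B'$ by $\zeta$. So it conjugates $\rho_t$ by $\zeta$. Now apply Proposition~\ref{prop:gen}.

\emph{The curve $C$ has genus $0$.} The cross-ratio $\bigl(\frac{1-s}{1+s}\bigr)^2$ makes $Y$ an \'etale double cover of $M_{0,4}$. The curve $C$ is a component of the fiber product of $Y$ with the cover given by the braid orbit. The two twists of Proposition~\ref{prop:braid} generate $\pi_1(M_{0,4})$, and they have order at most $2$ on this fiber product. So $C$ is dominated by a dihedral cover of type $(2,2,*)$, which has genus $0$.

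\emph{Descent.} We use the boundary point $s=1$, as is done for Harbater--Mumford components in \cite{DE}. There the marked curve degenerates to two lines, carrying $\{1,s\}$ and $\{-1,-s\}$. Let $\tau\in\Gal(\Qq((s-1)))$ have cyclotomic character $\chi$. Up to an inner automorphism, $\tau$ preserves the closed subgroups $\langle a,b\rangle$ and $\langle a',b'\rangle$ and sends $ab$ to $(ab)^\chi$. It sends each generator to a conjugate of its $\chi$-th power inside the relevant subgroup \cite{AMO,IN}. By Lemma~\ref{lem:factor} and \eqref{eq:glue},
\[\rho_t\circ\tau\sim\rho_{t^\chi}.\]
For $K=\Qq(\zeta_m)^+$, the class of $\rho_t$ is thus a $K((s-1))$-point of $\Omega/G$. Hence $C$ is defined over $K$ and is $K$-rational. So $G$ is regular over $K$.

Finally let $K_0\subset K$ be the fixed field of $\langle2,-1\rangle\subset(\Zz/m)^\times$, which has degree $\varphi(m)/2f$. The same argument shows that the image $C_0$ of $C$ in $\Omega/(G\rtimes\langle\phi\rangle)$ is a $K_0$-rational curve. The $f$ components $\phi^i(C)$ are distinct, because the class of $B$ determines $\lambda^{\pm1}$. So the cover of $C_0$ induced by $\Omega/\langle\phi\rangle$ is geometrically the above $G$-torsor. Thus $G$ is a geometric Galois group over $K_0$, and Lemma~\ref{lem:res} completes the proof. \qed

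\section{The other exceptional groups}\label{sec:exc}

Here we construct rigid triples in characteristic $0$ and reduce them modulo $2$. They are analogs of Belyi's triples \cite{Be}, with a long root element in place of a reflection. Reduction of rigid local systems at large primes was used by Yun \cite{Yu}. Our character estimates follow the use of wave front sets in \cite{BLST}.

\subsection{Dimension estimates}

Let $\bG$ be split and simply connected, of one of the types in the table below. Let $\bT$ be a split maximal torus and $W$ the Weyl group. Let $\cO$ be the class of long root elements, and $J$ the connected centralizer of a long root $\SL_2$. Let $y\in\bT$ be an element of finite order $e$ whose centralizer $L$ is as indicated. Put $Z=\bT$, except in type $E_8$, where $Z$ is the kernel of a root $\beta$.

Call $z\in Z$ \emph{generic} if $\omega(z)^e\ne1$ whenever $\omega$ is nontrivial on $Z$ and is a root or a conjugate of a fundamental weight. For a subgroup $M$, let $\alpha(M)$ be the maximum of $\dim u^M/\dim u^{\bG}$ over the unipotent elements $u\ne1$ of $M$. Put $\kappa=\frac12(1-\alpha(J))$.
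\[
\begin{array}{c|c|c|c|c|c|c}
\bG&L&\dim\cO,\ \dim y^{\bG},\ \dim z^{\bG}&J&\alpha(J)&\kappa&\alpha(L)\le\\ \hline
G_2&A_1T_1&6,\ 10,\ 12&\tilde A_1&1/4&3/8&1/3\\
D_4&A_1T_3&10,\ 22,\ 24&A_1^3&3/8&5/16&1/5\\
F_4&A_2\tilde A_1T_1&16,\ 40,\ 48&C_3&7/15&4/15&1/4\\
E_6&A_2A_1^2T_2&22,\ 62,\ 72&A_5&1/2&1/4&1/5\\
E_7&A_3A_2A_1T_1&34,\ 106,\ 126&D_6&5/9&2/9&1/5\\
E_8&A_4A_4&58,\ 200,\ 238&E_7&17/29&6/29&
\end{array}
\]
For generic $z$ the three dimensions add up to $2\dim\bG$. In type $E_8$ we have $e=5$.

The values of $\alpha$ come from \cite[Theorem 1.7]{BLST}, which also gives $\alpha(A_4A_2)\le1/4$ inside $E_7$. Those for $D_4$ are immediate. For $L\subset E_6$, the largest ratios for the various $\bG$-classes are $4/22$, $6/32$, $8/40$, $6/42$, $8/46$ and $10/50$.

In type $E_8$, the values of $\dim u^{\bG}$ for $u\in A_4A_4$ are as follows \cite{LS3}. The rows and columns are labelled by the classes of the two components, whose dimensions in $\SL_5$ are $0,8,12,14,16,18,20$.
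\[
\begin{array}{c|ccccccc}
&1&A_1&2A_1&A_2&A_2A_1&A_3&A_4\\ \hline
A_1&58&92\\
2A_1&92&112&128\\
A_2&114&136&146&156\\
A_2A_1&136&146&154&162&168\\
A_3&148&164&172&178&182&188\\
A_4&180&188&192&194&196&200&208
\end{array}
\]
Thus $d=\dim u^L$ satisfies
\begin{equation}\label{eq:E8}
d\le8,\qquad\text{or}\qquad d\ge12\ \text{ and }\ \dim u^{\bG}\ge5d+8.
\end{equation}

\begin{lemma}\label{lem:comm}
In large characteristic, let $u\in\bG$ be unipotent. Then the codimension $c(u)$ of $\cO\cap C(u)$ in $\cO$ is at least $\kappa\dim u^{\bG}$.
\end{lemma}

\begin{proof}
Let $x$ be a general point of a largest component of $\cO\cap C(u)$. Write $C(x)=JR$ with $R$ the unipotent radical, and let $\bar u\in J$ be the image of $u$. Let $r$ be the rank of $\bar u-1$ on $R/[R,R]$. This module is a subquotient of the tangent space of $\cO$ at $x$, so $c(u)\ge r$. Also $\dim\bar u^{\bG}=\dim\bar u^J+2r$, so
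\[\dim\bar u^J\le\frac{2\alpha(J)}{1-\alpha(J)}\,c(u).\]
Counting commuting pairs shows that the conjugates of $u$ in $C(x)$ with image in $\bar u^J$ form a set of dimension at least $\dim u^{\bG}-c(u)$. By \cite[Proposition 1.2]{Lu1}, this dimension is at most $\frac12(\dim u^{\bG}+\dim\bar u^J)$. Hence $\dim u^{\bG}\le2c(u)+\dim\bar u^J\le c(u)/\kappa$.
\end{proof}

\subsection{Character estimates}

We work over $\Ff_p$ with $p$ large, and implied constants do not depend on $p$. Write $\nu(M)$ for the number of positive roots of $M$.

Let $M$ be a rational Levi subgroup and $\psi$ an irreducible character of $M(\Ff_p)$, with Alvis--Curtis dual $D\psi$. By \cite[Theorem 11.2]{Lu2}, there is an integer $A(\psi)$ with $\psi(1)\asymp p^{A(\psi)}$ such that $D\psi$ vanishes on every element whose unipotent part $u$ has $\dim u^M>2A(\psi)$. If the center is disconnected, we first average $\psi$ over diagonal automorphisms. This does not change the values used below.

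We also use the following standard facts \cite{DM,Sh}. The span of the Green functions is stable under $D$ and under restriction to a geometric class, and it contains the characteristic function of each such class. The Green functions of a group $C$ are $O(p^{\nu(C)-\frac12\dim u^C})$ at $u$. The uniform projection of $D\psi$ is a combination of boundedly many Deligne--Lusztig characters, with bounded coefficients.

\begin{lemma}\label{lem:char}
\leavevmode
\begin{enumerate}
\item Let $s\in M(\Ff_p)$ be semisimple and $C=C_M(s)$. Then $|\psi(s)|\ll p^{\frac12\dim u^C}$ for some unipotent $u\in C$ with $\dim u^M\le2A(\psi)$.
\item If $\chi$ is an irreducible character of $\bG(\Ff_p)$ and $x\in\cO(\Ff_p)$, then $|\chi(x)|\ll p^{(1-\kappa)A(\chi)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Duality commutes up to sign with passage to $C$, and the dual of the regular character is constant on the unipotent elements \cite[Chapters 8, 9]{DM}. This gives
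\[\psi(s)=\pm p^{-\nu(C)}\sum_u(D\psi)(su),\]
where $u$ runs over the unipotent elements of $C(\Ff_p)$ with $\dim u^M\le2A(\psi)$. The range is a union of geometric classes, so we may replace $D\psi$ by its uniform projection. Each class then contributes $O(p^{\frac12\dim u^C})$.

(b) The set $\cO(\Ff_p)$ is a single class, and
\[|\cO(\Ff_p)|\,\chi(x)=\sum_u(D\chi)(u)\,(D1_\cO)(u),\]
where $u$ is unipotent with $\dim u^{\bG}\le2A(\chi)$. Again we may replace $D\chi$ by its uniform projection.

On Green functions, $D$ is $p^{-\nu(\bG)}$ times the Fourier transform restricted to the nilpotent cone \cite{Lu2,Le}. Let $X$ be the projectivized minimal nilpotent orbit. For $u\ne1$, let $X_u$ be its hyperplane section defined by $\log u$. Then
\[(D1_\cO)(u)=p^{-\nu(\bG)}\bigl(p\,|X_u(\Ff_p)|-|X(\Ff_p)|\bigr).\]
The variety $X$ is smooth of dimension $n=\dim\cO-1$, and the singular locus of $X_u$ has dimension $n-c(u)$. So the Gysin map $H^j(X_u)(-1)\to H^{j+2}(X)$ is bijective for $j>2n-c(u)$ \cite{Sk}. By Deligne's bounds the expression in parentheses is $O(p^{\dim\cO-c(u)/2})$. The corresponding bound for $u=1$ is trivial. Each class thus contributes $O(p^{(\dim u^{\bG}-c(u))/2})$ to $\chi(x)$. Apply Lemma~\ref{lem:comm}.
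\end{proof}

\subsection{Rigid triples}

We will use the following remark several times.

\smallskip
\noindent$(*)$ If $xyz=1$ on a module, and the $\mu$-eigenspace of $y$ has dimension $d$, then $\mu^{-1}$ is an eigenvalue of $z$ with multiplicity at least $d-{\rm rank}(x-1)$.

\begin{proposition}\label{prop:rigid}
For generic $z\in Z(\overline\Qq)$, the triples in $\cO\times y^{\bG}\times z^{\bG}$ with product $1$ form a single conjugacy class $\rho_{y,z}$. No proper parabolic subgroup contains such a triple.
\end{proposition}

\begin{proof}
\emph{Levi subgroups.} Suppose that a proper Levi subgroup $M'$ contains conjugates $y',z'$ of $y,z$ with $y'z'\in[M',M']$. Every fundamental weight $\omega$ that is a character of $M'$ then has $\omega(z')^e=1$. By genericity it must correspond to $\pm\beta$. Hence
\begin{equation}\label{eq:levi}
\bG=E_8,\quad M'=E_7T_1,\quad y',z'\in E_7,\quad C_{M'}(y')\text{ has type }A_4A_2.
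\end{equation}

\emph{Irreducibility.} Projecting a triple from a parabolic to its Levi factor leads to \eqref{eq:levi}. On the $56$-dimensional module of $E_7$, a root element has rank $12$. The element $y'$ fixes a subspace of dimension $(48-33-3)/2=6$, so it has a nontrivial eigenvalue of multiplicity at least $13$. By $(*)$, $z'$ has an eigenvalue of order $5$. This contradicts genericity.

So every orbit of triples has dimension $\dim\bG$. Take large primes $p$ that split completely in a number field over which $y$, $z$ and all components of the variety of triples are defined. By the Frobenius formula and Lang--Weil, it suffices to show that
\[\sum_{\chi\ne1}\frac{\chi(x)\chi(y)\chi(z)}{\chi(1)}\longrightarrow0,\]
where $\chi$ runs over the irreducible characters of $\bG(\Ff_p)$.

\emph{Grouping the characters.} Let $\chi$ lie in the Lusztig series of $s$, and let $M^*$ be the smallest Levi subgroup of the dual group containing the full centralizer of $s$. Then $\chi=\pm R_M^{\bG}\psi$ with $\psi$ irreducible \cite[Theorem 13.25]{DM}. Each $t\in Z(M^*)^\circ(\Ff_p)$ gives a linear character $\hat t$ of $M(\Ff_p)$. Up to conjugacy and such twists, there are boundedly many pairs $(M,\psi)$.

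It therefore suffices to fix $(M,\psi)$ and to sum over the characters $\chi_t=\pm R_M^{\bG}(\hat t\psi)$, where $st$ is fixed by no element of $W\smallsetminus W_M$. The values $\chi_t(1)$ and $\chi_t(x)$ do not depend on $t$. Moreover
\[\chi_t(y)=\sum_{y'}\pm\,[C_{\bG}(y')(\Ff_p):C_M(y')(\Ff_p)]_{p'}\;\hat t(y')\,\psi(y'),\]
with boundedly many conjugates $y'\in M(\Ff_p)$ of $y$. The same formula holds for $z$.

By inclusion--exclusion, $\sum_t\hat t(y'z')$ is a bounded combination of sums over cosets of groups $Z(M'^*)^\circ(\Ff_p)$, where $M'\supset M$ is a rational Levi subgroup. Such a sum vanishes unless $y'z'\in[M',M']$. So either $M'=\bG$ and the sum is $O(1)$, or \eqref{eq:levi} holds and the sum is $O(p)$.

\emph{The estimate.} Put $A=A(\chi)=A(\psi)+\nu(\bG)-\nu(M)$ and $L'=C_{M'}(y')$. Apply Lemma~\ref{lem:char}(a) to $\psi(y')$, and induce the resulting unipotent class from $C_M(y')$ to $L'$. This bounds the $y'$-term by $O(p^{\nu(L)-\nu(L')+d/2})$. Here $d=\dim u^{L'}$ for a unipotent $u\in L'$ with
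\[\dim u^{M'}\le2\bigl(A-\nu(\bG)+\nu(M')\bigr).\]
The $z'$-term is $O(p)$ in type $E_8$ and $O(1)$ otherwise. Also $\chi(x)/\chi(1)\ll p^{-\kappa A}$, and $A\ge\frac12\dim\cO$. We check that the total exponent of $p$ is always negative.

If $\bG\ne E_8$, it is at most $(\alpha(L)-\kappa)A<0$. If $M'=\bG=E_8$, it is $1+\frac d2-\frac6{29}A$. By \eqref{eq:E8} this is at most $-1$ for $d\le8$, and at most $\frac{10-d}{58}$ for $d\ge12$. In case \eqref{eq:levi} we have $d\le26$ and $A\ge57+2d$, so the exponent is
\[9+\frac d2-\frac6{29}A\le\frac{5d-162}{58}<0.\qedhere\]
\end{proof}

\subsection{Reduction modulo $2$}

View $\rho_{y,z}$ as a local system on $\Pp^1\smallsetminus\{0,1,\infty\}$. It has finite centralizer, and its class dimensions add up to $2\dim\bG$, so it is cohomologically rigid. Klevdal and Patrikis \cite[Theorem 1.2]{KP} proved that an irreducible, cohomologically rigid $\bG$-local system with quasi-unipotent local monodromy can be conjugated into the points of $\bG$ over a ring of algebraic integers. This applies when $z$ has finite order.

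Fix an embedding $\overline\Qq\subset\overline\Qq_2$. We can then reduce $\rho_{y,z}$ modulo $2$ and project it to the adjoint group $\Gad$. By \cite{Se}, the closed orbit in the orbit closure of the result is determined by the values of the finitely generated ring $I=\Zz[\Gad\times\Gad]^{\Gad}$. Call this closed orbit the \emph{semisimplified reduction}.

\begin{lemma}\label{lem:red}
For torsion points $z$ in a dense open subset of $Z$, the semisimplified reduction depends only on the reduction $z_0\in Z(\overline\Ff_2)$ of $z$. Denote it by $\bar\rho_{y,z_0}$. The map $z_0\mapsto\bar\rho_{y,z_0}$ is a morphism from $Z_{\overline\Ff_2}$ to ${\rm Spec}\,I$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rigid}, each generator of $I$ takes on $\rho_{y,z}$ the value of a rational function $P/Q$ of $z$, on a dense open set $Z'$. Write it in lowest terms. It is integral at all torsion points of $Z'$.

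Suppose $Q$ is not a unit on $Z$. Choose a point where $Q=0$ and $P\ne0$, and reduce it modulo a large prime. The torsion points with this reduction are Zariski dense, and $P/Q$ is not integral at them. So $P/Q$ is a Laurent polynomial. Its coefficients are integral at $2$, as one sees by averaging against characters over a torsion coset of $Z[N]$ inside $Z'$, with $N$ large and odd.
\end{proof}

Write $\bar\rho_{y,z_0}=(\bar x,\bar y,\bar z)$. Then $\bar x$ is trivial or a long root element. The semisimple parts of $\bar y,\bar z$ are conjugate to the reductions of $y,z$.

Let $q=2^f$, and let $F$ be the $q$-Frobenius composed with a pinned automorphism. Lift $F$ to an automorphism $\Phi$ of $\bG(\overline\Qq_2)$, using an element of $\Gal(\Qq_2)$. We are free to prescribe its action on the roots of unity of $2$-power order. Suppose that, for some central $c$ and some $w\in W$ preserving $Z$,
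\begin{equation}\label{eq:F}
\Phi(y)\sim cy,\qquad wF(z_0)=c^{-1}z_0.
\end{equation}
In $\Gad$, the triple $\Phi(\rho_{y,z})$ is then $\rho_{y,z'}$, where $z'=c\,w\Phi(z)$ also reduces to $z_0$. So $\bar\rho_{y,z_0}$ is $F$-stable. By Lang's theorem we may take it inside $\Gad^F$.

\subsection{Generation}

We now choose $y$ and $z_0$. Let $\omega_i^\vee$ be the fundamental coweights, in Bourbaki's numbering.
\[
\begin{array}{c|c|c}
\text{group}&y&\text{order of $z_0$ in $\Gad$}\\ \hline
G_2(q),\ q\ge4&\omega_1^\vee(\zeta_{q+1})&q^2+q+1\\
{}^3D_4(q)&(\omega_1^\vee+\omega_3^\vee+\omega_4^\vee)(\zeta_8)&q^4-q^2+1\\
F_4(q),\ q\ge4&\omega_3^\vee(\zeta_{q+1})&q^4-q^2+1\\
F_4(2)&\omega_3^\vee(\zeta_{24})&17\\
E_6^{\pm}(q)&y_0\cdot(\omega_3^\vee+\omega_5^\vee)(\zeta_8)&q^6\pm q^3+1\\
E_7(q)&\omega_4^\vee(\zeta_8),\ \text{ or }\omega_4^\vee(\zeta_7)\text{ if }7\mid q-1&(q+1)(q^6-q^3+1)\\
E_8(q)&\text{of order }5&\ell
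\end{array}
\]
Outside type $E_8$, the image of $z_0$ is conjugate to a generator of a cyclic maximal torus of $\Gad^F$ of the given order. In type $E_6$ this determines $c$. We then choose $y_0$ of odd order in the torus $Z(L)$ with $F(y_0)=cy_0$, by Lang's theorem. In the other types $c=1$.

In type $E_8$, let $\ell$ be a prime modulo which $2$ has order $14f$; it exists by Zsigmondy's theorem. Let $z_0\in\SL_7\subset E_7$ have eigenvalues $\zeta_\ell^{(-q)^i}$ for $0\le i\le6$. Its centralizer is $A_1T_7$, and we take for $w$ the negative of a $7$-cycle. In all cases \eqref{eq:F} holds.

\begin{proposition}\label{prop:gen2}
With these choices, $H=\langle\bar x,\bar z\rangle$ equals $\Gad^F$.
\end{proposition}

\begin{proof}
The semisimple parts of $\bar y$ and $\bar z$ have different orders, so $\bar x$ is a long root element. If $\bar x$ lies in a connected subsystem subgroup, it is a long root element of one factor \cite[Proposition 1.13]{LLS}. If $\bar x$ inverts an element of odd order, that element is a product of two long root elements. It then lies in a long root $\SL_2$, so its centralizer contains a conjugate of $J$.

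Outside type $E_8$, the maximal subgroups of the simple group that contain our torus are known \cite{We,Co,CST,BBR}. We exclude them in turn.

\emph{Type $G_2$.} The only one is $\SL_3(q).2$. The element $\bar x$ cannot invert the center of $\SL_3$, so it is a transvection. Since $\bar y$ has a repeated eigenvalue, $(*)$ gives a contradiction.

\emph{Type ${}^3D_4$.} The only one is $\langle\bar z\rangle.4$. Its involutions invert the regular element $\bar z$.

\emph{Type $F_4$, $q\ge4$.} There are two, both of the form ${}^3D_4(q).3$, and $H$ would lie in ${}^3D_4(q)$. The short root subgroup $D_4$ contains no long root element. In the long root $D_4$, on an $8$-dimensional module, $\bar x-1$ has rank $2$ and $\bar y$ has an eigenspace of dimension at least $3$. This contradicts $(*)$.

\emph{The group $F_4(2)$.} There are two, both isomorphic to $\Sp_8(2)$. The element $\bar y$ is conjugate into $\omega_3^\vee(\zeta_3^{\pm1})R$, where $R$ is the radical of the parabolic with Levi factor $L$. So its unipotent part $u$ is trivial or a short root element. On the natural module, the ranks of $\bar x-1$ and $u-1$ are at most $(1,2)$ or at most $(2,1)$. The three eigenspaces of $\bar y$ then have total dimension at least $6$ or $7$, respectively. By $(*)$, $\bar z$ has an eigenvalue of order dividing $3$, which is false.

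\emph{Type $E_6^\pm$.} The only one is $A_2^\pm(q^3).3$. Its involutions project nontrivially to all three factors of $A_2^3$, so they are not root elements. Hence $H$ contains the simple group. It also contains a maximal torus of $\Gad^F$, so $H=\Gad^F$.

\emph{Type $E_7$.} The only one is $((E_6T_1).2)^F$. The element $\bar x$ cannot invert $T_1$, so $\bar x\in E_6$. The images of $\bar y$ and $\bar z$ in $E_6T_1/E_6$ then have the same order. But the second has order $q+1$, and the order of $\bar y$ is prime to $q+1$.

\emph{Type $E_8$.} We use the description of the maximal subgroups in \cite[Theorem 8]{LS1}, with the tables in \cite{LSS,LS2}. A maximal subgroup of order divisible by $\ell$ is a parabolic of type $E_7$, a subgroup of type $A_1E_7$, $D_8$ or ${}^2A_8.2$, or one of the almost simple groups treated below. Our triple has a closed orbit, so the parabolic case reduces to the case $A_1E_7$.

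In $A_1E_7$ the semisimple part of $\bar z$ lies in $E_7$. Comparing orders in each factor gives first $\bar x\in E_7$ and then $\bar y\in E_7$. As in Proposition~\ref{prop:rigid}, $\bar z$ has an eigenvalue of order $5$, which is false.

In $D_8$, on the natural module, $(*)$ gives $\bar z$ at least $16-10=6$ eigenvalues of order dividing $5$. But $14$ of its eigenvalues have order $\ell$. In $A_8.2$, the element $\bar x$ cannot invert the center, so we may lift the triple to $\SL_9$. Then $\bar z$ has at least $9-5=4$ eigenvalues of order dividing $5$. But $7$ of its eigenvalues have order divisible by $\ell$.

There remain the almost simple subgroups. The socle is in the finite list of \cite{LS2}, or has rank at most $4$ over a field of at most $16$ elements, or is ${\rm PSL}_2(2^a)$ or ${}^2B_2(2^a)$ with $a\le10$. The prime $\ell$ divides the order of the socle, and $14$ divides the order of $2$ modulo $\ell$. This leaves ${\rm PSL}_2(29)$, ${\rm PSL}_2(2^a)$ and ${}^2B_2(2^a)$. In these cases four conjugates of $\bar x$ generate a group containing the socle \cite{GS}. That group fixes a subspace of ${\rm Lie}(E_8)$ of dimension at least $248-4\cdot58=16$. But $z_0$ fixes a subspace of dimension only $10$.
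\end{proof}

\subsection{Descent}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By the results recalled in the introduction and Theorem~\ref{thm:Q}(a), it remains to treat the groups in the last table.

The $2$-adic representation $\rho_{y,z}$ extends to the profinite fundamental group. An element $\tau\in\Gal(\Qab)$ preserves the conjugacy class of each inertia generator. So $\rho_{y,z}\circ\tau$ is conjugate to $\rho_{y,z}$, by Proposition~\ref{prop:rigid}, and the two have the same semisimplified reduction. Its image $\Gad^F$ lies in no proper parabolic, so no semisimplification is needed.

The group $\Gad^F$ has trivial center and is its own normalizer in $\Gad$. The corresponding Galois cover therefore has field of moduli $\Qab$, and it descends to $\Qab$ as a Galois cover.

This group is simple except in type $E_6^\pm$, where the simple subgroup may have index $3$. That subgroup contains $\bar x$, so the cubic subcover has only two branch points and is rational over $\Qab$. The simple group is then a regular Galois group over this subcover.
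\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}(b)]
Take $y$ of order $7$ in type $E_7$ and of order $5$ in type $E_8$. By \cite[Theorem 11.7]{GT}, there are finitely many irreducible modules such that a finite subgroup of $\Gad(\overline\Ff_2)$ acting irreducibly on all of them is conjugate to some $\Gad(\Ff_{2^f})$. The set of $z_0$ for which $\bar\rho_{y,z_0}$ is irreducible on these modules is open, by Lemma~\ref{lem:red}. It is non-empty, by Proposition~\ref{prop:gen2} for large $q$. So it contains points $z_0$ of order $7^a$ with $a$ arbitrarily large, and these give infinitely many values of $f$.

Let $\tau\in\Gal(\Qq)$ have cyclotomic character $\chi$. By Proposition~\ref{prop:rigid}, $\rho_{y,z}\circ\tau\sim\rho_{y^\chi,z^\chi}$. We have $\chi\equiv\pm2^j\pmod{7^a}$ for some $j$. Also $-1\in W$, and in type $E_8$ the class of $y$ is rational. By Lemma~\ref{lem:red}, $\bar\rho_{y,z_0}\circ\tau$ is thus conjugate to the image of $\bar\rho_{y,z_0}$ under the $2^j$-Frobenius. So the kernel of $\bar\rho_{y,z_0}$ is stable under $\Gal(\Qq)$. Lemma~\ref{lem:res} with $n=1$ completes the proof.
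\end{proof}

\end{document}
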